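\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\ep}{\epsilon}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Slow flows over large obstacles]{Exact slow flows over large obstacles with exponentially small ripples downstream}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study steady two-dimensional gravity flow over an obstacle on the bed of a channel. The obstacle may have any size and shape, so long as it is submerged. We prove that for every sufficiently small Froude number the full free boundary problem has a solution which is uniform upstream and converges downstream to a Stokes wave of exponentially small amplitude. When the obstacle is a step, we find the leading order asymptotics of this amplitude and show that it is not zero. For steps, this gives a rigorous resolution of Ogilvie's low speed paradox. The construction uses Beale's ansatz in the form that Faver and Wright gave it for diatomic lattices.
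\end{abstract}

\maketitle

A stream of water of depth $h$ and speed $U_0$ runs along a flat bed and meets an obstacle. Behind the obstacle the bed is flat again, possibly at a different level. The motion is steady, planar, incompressible and irrotational. The bed and the free surface are streamlines, and on the surface the speed $q$ and the elevation $y$ satisfy Bernoulli's law
\[
\tfrac12q^2+\mathrm{g}y=\tfrac12U_0^2,
\]
where $\mathrm g$ is the acceleration of gravity. The Froude number is $F:=U_0/\sqrt{\mathrm gh}$. For $F<1$ one expects a train of waves behind the obstacle and none ahead of it. This is the nonlinear version of a problem of Kelvin \cite{Kelvin}, and it is the basic model of wave resistance.

The existence theorems for $F<1$ that we know of perturb a uniform stream. They fix $F$ and require the disturbance to be small. See Nalimov \cite{Nalimov} and Mielke \cite{Mielke} for small bumps, and Pagani \& Pierotti \cite{PP} for thin bodies. Here we fix the obstacle and let the speed be small. The surface should then be nearly flat, and one can expand the flow in powers of $F^2$ about the flow under a rigid lid. But no term of that expansion contains a wave. This difficulty was raised by Ogilvie \cite{Ogilvie} in 1968 and is called the low speed paradox.

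The accepted explanation is that the series diverges and the waves are exponentially small. Chapman \& Vanden-Broeck \cite{CVB} computed them for a step by formal exponential asymptotics. Their method has been extended to other beds \cite{LMB} and to ship hulls \cite{TCV}. These works take the existence of the flow for granted and do not bound their errors. To our knowledge there is no existence theorem for a general fixed obstacle as $F\to0$, and no rigorous lower bound for the waves in that limit.

The obstruction is that the limit is singular. The small parameter $F^2$ multiplies the highest derivative, and there are linear waves, with wavenumber of order $F^{-2}$, that stand still in the stream. Faver \& Wright \cite{FW} met the same obstruction in diatomic lattices, where the standing waves belong to the optical band. Following Beale \cite{Beale} and Amick \& Toland \cite{AT}, they write the solution as a known core, plus an exact periodic wave, plus a localized remainder. A solvability condition selects the amplitude of the periodic wave. The equations are then solved by an iteration which is bounded at one decay rate and contracts at a slower one.

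We apply this idea to the channel. Our core is not small, so the resonant wavenumber varies by a large amount along the stream. (A variable resonance also occurs in \cite{HW}.) Our ripple lies on one side only, so its phase is also unknown. We obtain the following.

\begin{theorem}\label{T1}
Fix any submerged obstacle. For every sufficiently small $F$ there is a steady flow over it which is uniform far upstream and is within $O(F^2)$ of the flow under a rigid lid. Downstream it converges exponentially fast to an exact Stokes wave whose amplitude is at most $Ch\,e^{-c/F^2}$.
\end{theorem}

Beale's method gives only upper bounds for the ripple. For a step we go further.

\begin{theorem}\label{T2}
Suppose the bed is a step, up or down and of any height, whose face is straight and has inclination $\alpha\in(0,\pi/2]$. Let $h_{\min}$ be the smaller of the two depths and put $\nu:=2\alpha/(\pi+3\alpha)$. As $F\to0$, the amplitude of the Stokes wave is
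\[
\big(C+o(1)\big)\,h\,F^{\,2-6\nu}\exp\Big(-\frac{\mathrm g\,h_{\min}^3}{U_0^2h^2}\Big),\qquad C>0.
\]
In particular the waves are present at every sufficiently low speed.
\end{theorem}

A law of this form is what the formal theory \cite{CVB,LMB} predicts. For a vertical step the prefactor is $F^{-2/5}$.

The paper is arranged as follows.
\begin{itemize}
\item Section \ref{S1} rewrites the problem on a strip.
\item Section \ref{S2} builds a waveless approximate flow and linearizes about it.
\item Section \ref{S3} constructs the Stokes waves with estimates uniform in $F$.
\item Section \ref{S4} makes Beale's ansatz and derives the equation for the amplitude.
\item Section \ref{S5} states the key estimates and deduces existence. It also contains Theorems \ref{M1} and \ref{M2}, the precise forms of the two results above.
\item Section \ref{S6} proves the key estimates.
\item Sections \ref{S7} and \ref{S8} determine the size of the ripple.
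\item Section \ref{S9} lists some questions that remain.
\end{itemize}

\section{Nondimensionalization and the hodograph equations}\label{S1}

Measure lengths in units of $h$ and speeds in units of $U_0$, and put $\ep:=F^2$. A \emph{bed} is a simple curve in $\{y<0\}$ which, outside a bounded set, coincides with $y=-1$ on the left and with $y=-d$ on the right, for some $d>0$. It need not be smooth or a graph.

Let $w=\varphi+i\psi$ be the complex potential and $\Sigma:=\{-1<\psi<0\}$. A \emph{steady flow} is a conformal map $z(w)$ of $\Sigma$ that takes $\psi=-1$ onto the bed, is $C^1$ up to $\psi=0$, has $z'\to1$ as $\varphi\to-\infty$, and satisfies
\begin{equation}\label{bern}
\Im z+\frac\ep2\big(|z'|^{-2}-1\big)=0\quad\text{on }\psi=0.
\end{equation}

Let $f$ be a conformal map of $\Sigma$ onto the region between the bed and the line $y=0$ that preserves the two ends. This is the flow under a rigid lid. By reflection, $f$ is univalent on $|\Im\zeta|<1$, with $f$ real and $f'>0$ on $\R$. Reflecting also in the flat parts of the bed gives
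\[
f'(\zeta)=1+O(e^{\pi\Re\zeta})\ \text{ upstream},\qquad f'(\zeta)=d+O(e^{-\pi\Re\zeta})\ \text{ downstream}.
\]
We seek
\begin{equation}\label{zW}
z=f(w+W(w)),
\end{equation}
where $W$ is holomorphic in $\Sigma$ and real on $\psi=-1$. If $W'$ is uniformly small, then $z$ is univalent and takes $\psi=-1$ onto the bed. So only \eqref{bern} remains to be solved.

Put $\hat u(k):=\frac1{2\pi}\int u e^{-ik\varphi}d\varphi$. Let $K$ and $E$ be the Fourier multipliers with symbols
\[
k\coth k\qquad\text{and}\qquad e(k):=k\coth k-k=\frac{2k}{e^{2k}-1}.
\]
For real $u$ we have $Eu=Ku+iu'$. Since $e(k)e^{-k\psi}=O(1+|k|)$ uniformly for $-2\le\psi\le0$, the function $Eu$ extends holomorphically to that strip, with the same estimates on every horizontal line. It is real on $\psi=-1$. If $u$ decays exponentially upstream, we call
\[
U(w):=\int_{-\infty}^wEu
\]
the \emph{completion} of $u$. It is real on $\psi=-1$. On $\psi=0$ it equals $X+iu$, where $X:=\int_{-\infty}^\varphi Ku$.

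Both symbols are holomorphic for $|\Im k|<\pi$, so $K$ and $E$ map $e^{b\varphi}H^{m+1}$ to $e^{b\varphi}H^m$ for $|b|<\pi$. We let $H^m_\beta$ be the space of real functions with $\|u\|_{m,\beta}:=\|\cosh(\beta\varphi)u\|_{H^m}<\infty$. We write $\jb x:=(1+x^2)^{1/2}$ and $G^*(w):=\overline{G(\bar w)}$. Constants $c,C$ never depend on $\ep$, which is always taken small.

\section{The formal low speed limit}\label{S2}

The depth $d_\ep$ of the uniform stream far downstream is the root near $d$ of
\begin{equation}\label{dep}
d_\ep-d+\frac\ep2(d_\ep^{-2}-1)=0.
\end{equation}
Thus $d_\ep=d+\frac\ep2(1-d^{-2})+O(\ep^2)$. Put $\delta:=d_\ep/d-1$. For $g$ holomorphic near $\R$, the left side of \eqref{bern} with $z=g$ is the restriction to $\R$ of the \emph{residual}
\[
b:=\frac{g-g^*}{2i}+\frac\ep2\Big(\frac1{g'\,g^{*\prime}}-1\Big).
\]

\begin{lemma}\label{approx}
For each $N\ge1$ there are $\gamma\in(0,1)$, $\psi_0>0$ and a function $W_0$, holomorphic for $-1\le\psi<\psi_0$, real on $\psi=-1$ and vanishing at $\varphi=-\infty$, such that
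\[
|W_0'-\delta\mathbf 1_{\varphi>0}|+|W_0''|\le C\ep e^{-\gamma|\varphi|}.
\]
The residual of $g:=f(w+W_0)$ satisfies $|b|\le C\ep^Ne^{-\gamma|\varphi|}$ for $|\psi|<\psi_0$.
\end{lemma}

\begin{proof}
Write $O_{loc}(t)$ for a holomorphic function bounded by $Cte^{-\gamma|\varphi|}$ on a strip about $\R$. The strip and $\gamma$ may shrink at each step. This class is preserved by differentiation and by $E$.

For $N=1$ take $W_0=\delta\log(1+e^{w+i})$. Since $f^*=f$, the quotient $(g-g^*)/(W_0-W_0^*)$ is an average of $f'$. Hence $b=O_{loc}(\ep)$ by \eqref{dep}.

Suppose $g$ works for $N$. Then $g''=O_{loc}(1)$ and $g'-g^{*\prime}=O_{loc}(\ep)$. Let $U$ be the completion of $u:=-2b/(g'+g^{*\prime})$. Then $U=O(\ep^N)$, $U'=O_{loc}(\ep^N)$ and $U-U^*=2iu$. By Taylor's theorem the residual of $g(w+U)$ is
\[
b+\tfrac12(g'+g^{*\prime})u+\tfrac1{4i}(g'-g^{*\prime})(U+U^*)+O_{loc}(\ep^{2N}+\ep^{N+1})=O_{loc}(\ep^{N+1}).
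\]
The new $W_0$ is $U+W_0(w+U)$, which has the stated properties.
\end{proof}

We choose $N$ in Section \ref{S5}. We now look for $z=g(w+U)$, where $U$ is the completion of a new unknown $u$. Then \eqref{bern} reads
\[
B(u):=\Im g(\varphi+U)+\frac\ep2\Big(|g'(\varphi+U)(1+U')|^{-2}-1\Big)=0.
\]
Expanding about $u=0$ gives
\begin{equation}\label{expand}
|g'|^2B(u)=Lu+|g'|^2(b+b'X)+\text{quadratic terms},\qquad L:=V-\ep K,
\end{equation}
where
\[
V(\varphi):=|g'|^2\,\partial_\psi\Big(\Im g+\frac\ep2|g'|^{-2}\Big)\Big|_{\psi=0}.
\]
We have $c\le V\le C$. Moreover $V$ tends to $1$ upstream and to $d_\ep^3$ downstream at the rate $e^{-\gamma|\varphi|}$, together with all its derivatives and uniformly in $\ep$. The operator $L$ is resonant at the local wavenumber $V(\varphi)/\ep$.

\section{Periodic solutions}\label{S3}

Far downstream, $B$ and $L$ become
\[
B_+(u):=d_\ep u+\frac{\ep}{2d_\ep^2}\big(|1+Eu|^{-2}-1\big),\qquad L_+:=d_\ep^3-\ep K.
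\]
Periodic solutions of $B_+(u)=0$ are Stokes waves over the bed $y=-d$, with the same flux and Bernoulli constant as our stream. Their elevation is $d_\ep-d+d_\ep u$.

The symbol of $L_+$ is $\ell(k):=d_\ep^3-\ep k\coth k$. It has one positive zero $k_+$, and $k_+=d_\ep^3/\ep+O(e^{-c/\ep})$.

From now on $M$ denotes an absolute constant, which may increase finitely many times. It does not depend on $N$.

\begin{lemma}\label{stokes}
For $A\in\C$ with $|A|\le c\ep$ there is a solution $\St_A$ of $B_+(\St_A)=0$ with period $2\pi/k_A$, where $k_A=k_++O(|A|\ep^{-2})$. For $j\le4$,
\begin{equation}\label{SA}
\partial^j_\varphi\big(\St_A-\Re(Ae^{ik_A\varphi})\big)=O(|A|^2\ep^{-1-j}).
\end{equation}
The function $T_A:=\St_A-\Re(Ae^{ik_+\varphi})$ satisfies, for $j\le4$,
\begin{equation}\label{TA}
|\partial_\varphi^jT_A|\le C\ep^{-M}|A|^2\jb\varphi,\qquad |\nabla_A\partial^j_\varphi T_A|\le C\ep^{-M}|A|\jb\varphi.
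\end{equation}
\end{lemma}

\begin{proof}
We use the argument of Crandall \& Rabinowitz \cite{CR}. Put $u=\ep s(\kappa k_+\varphi)$ with $s$ even and $2\pi$-periodic. The equation becomes
\[
s+\frac1{2d_\ep^3}\big(|1+E_\kappa s|^{-2}-1\big)=0,
\]
where $E_\kappa$ multiplies the $j$th Fourier coefficient by $\ep\, e(j\kappa k_+)$. Near $(s,\kappa)=(0,1)$ the left side is a smooth map from even $H^6$ functions to even $H^5$ functions, with bounds uniform in $\ep$.

Substitute $s=t(\cos+s_1)$ with $s_1\perp\cos$, and divide by $t$. At $t=0$, $s_1=0$, $\kappa=1$, the derivative in $\kappa$ is $(-1+o(1))\cos$. The derivative in $s_1$ is diagonal with entries $\ell(jk_+)/d_\ep^3$, which are $1+o(1)$ for $j=0$ and $(1-j)(1+o(1))$ for $j\ge2$. The implicit function theorem therefore gives smooth $s_1(t)$ and $\kappa(t)$ for $|t|\le c$, uniformly in $\ep$.

Take $t=|A|/\ep$, $k_A=\kappa k_+$ and $\St_A=\ep s(k_A\varphi+\arg A)$. This gives \eqref{SA}. Differentiating in polar coordinates in $A$ gives \eqref{TA}.
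\end{proof}

The factor $\jb\varphi$ in \eqref{TA} comes from the dependence of the period on the amplitude. As in \cite{FW}, it will cost us some decay.

\section{The nanopteron equations}\label{S4}

\subsection{Beale's ansatz}
Fix a smooth function $\chi$ with $\chi=0$ for $\varphi\le0$ and $\chi=1$ for $\varphi\ge1$. We look for
\[
u=\chi\St_A+\eta,
\]
where the unknowns are the complex amplitude $A$ and a localized function $\eta$. Put
\begin{align*}
\mathcal L(A,\eta)&:=L\big(\chi\Re(Ae^{ik_+\varphi})+\eta\big),\\
\Rc(A,\eta)&:=|g'|^2B(\chi\St_A+\eta)-\mathcal L(A,\eta).
\end{align*}

\subsection{The solvability condition}
If $\eta$ is localized, then the Fourier transform of $L_+\eta$ vanishes at $\pm k_+$. So a localized forcing $G_1$ is in general not of the form $L_+\eta$. The ripple repairs this. The function $L_+(\chi e^{ik_+\varphi})$ is localized, and its transform is
\[
\ell(k)\,\frac{\widehat{\chi'}(k-k_+)}{i(k-k_+)}.
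\]
This equals $\ell'(k_+)/2\pi i$ at $k_+$ and vanishes at $-k_+$. Hence for real $G_1$, the transform of $G_1-L_+(\chi\Re(Ae^{ik_+\varphi}))$ vanishes at $\pm k_+$ exactly when
\begin{equation}\label{select}
A=4\pi i\,\hat G_1(k_+)/\ell'(k_+).
\end{equation}

\subsection{The final system}
We will use \eqref{select} to invert $\mathcal L$. The equation $B(u)=0$ then becomes
\begin{equation}\label{fp}
(A,\eta)=-\mathcal L^{-1}\Rc(A,\eta).
\end{equation}

\section{Existence and the main results}\label{S5}

\subsection{Key estimates}
Put $\beta:=\gamma/8$, $\rho:=\ep^{N/2}$ and $\|(A,\eta)\|_\beta:=|A|+\|\eta\|_{3,\beta}$. Let $\mathcal B$ be the ball $\|(A,\eta)\|_{2\beta}\le\rho$.

\begin{proposition}\label{key}
There is an absolute constant $M$ such that the following hold for $N\ge4M+40$ and small $\ep$.
\begin{enumerate}[(i)]
\item (Linear estimate) For $\beta'=\beta$ and $\beta'=2\beta$, the map $\mathcal L:\C\times H^3_{\beta'}\to H^2_{\beta'}$ is invertible and $\|\mathcal L^{-1}\|\le C\ep^{-M}$.
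\item (Mapping estimate) On $\mathcal B$ we have $\|\Rc\|_{2,2\beta}\le C\ep^{N-M}$.
\item (Lipschitz estimate) On $\mathcal B$ we have
\[
\|\Rc(A,\eta)-\Rc(\tilde A,\tilde\eta)\|_{2,\beta}\le C\ep^{-M}\rho\,\|(A-\tilde A,\eta-\tilde\eta)\|_\beta.
\]
\end{enumerate}
\end{proposition}

The proof is in Section \ref{S6}.

\subsection{Existence}
Take $N=4M+40$. By (i) and (ii), the right side of \eqref{fp} maps $\mathcal B$ into itself. By (i) and (iii) it is a contraction in the weaker norm $\|\cdot\|_\beta$. The ball $\mathcal B$ is complete in that norm because it is weakly compact in the stronger one. So \eqref{fp} has a unique solution in $\mathcal B$.

The resulting map has the form \eqref{zW}, with
\[
1+W'=(1+U')\big(1+W_0'(w+U)\big).
\]
Define the periodic function $W_A':=(1+\delta)(1+E\St_A)-1$. Since $\ep^{-M}\rho\le\ep^{20}$, Lemma \ref{approx} shows that in $\overline\Sigma$, for $j=0,1$,
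\begin{equation}\label{H}
\begin{gathered}
|\partial^jW'|\le C\ep e^{\beta\varphi}\quad(\varphi\le0),\qquad
|\partial^j(W'-W_A')|\le C\ep e^{-\beta\varphi}\quad(\varphi\ge0),\\
|A|\le\ep^{20}.
\end{gathered}
\end{equation}
In particular $W'=O(\ep)$, so $z$ is a steady flow. Downstream, $z'$ converges exponentially to $d_\ep(1+E\St_A)$. We call $a:=d_\ep|A|$ the \emph{amplitude} of the flow. It is the amplitude of the first harmonic of the elevation of the limiting Stokes wave.

\subsection{The main results}

\begin{theorem}\label{M1}
For every bed there are $\ep_0,\beta,c,C>0$ such that for each $\ep\in(0,\ep_0)$ there is a steady flow \eqref{zW} which satisfies \eqref{H}. Its amplitude obeys $a\le Ce^{-c/\ep}$.
\end{theorem}

\begin{theorem}\label{M2}
Suppose that $d\ne1$ and that the two levels of the bed are joined by a segment of inclination $\alpha\in(0,\pi/2]$. Put $\nu:=2\alpha/(\pi+3\alpha)$ and $H:=\min(1,d^3)$. Every family of steady flows that satisfies \eqref{H}, with $C$ and $\beta$ independent of $\ep$, has
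\begin{equation}\label{law}
a=(1+o(1))\,|\Lambda|\,d^4e^{c_d}\Big(\frac{|1-d^{-\pi/\alpha}|}{\pi+3\alpha}\Big)^{3\nu}\ep^{1-3\nu}e^{-H/\ep}.
\end{equation}
Here $c_d=-3\log d$ if $d>1$, and $c_d=\frac32(1-d^2)$ if $d<1$. The constant $\Lambda=\Lambda(\nu)$ is defined in Lemma \ref{inner} and is not zero. In particular, for small $\ep$ no steady flow satisfies \eqref{H} with $A=0$.
\end{theorem}

Given Proposition \ref{key}, only the statements about $a$ remain. They are proved in Section \ref{S7}.

\section{The proof of Proposition \ref{key}}\label{S6}

\subsection{An estimate with a one-sided weight}
Let $\tau=\pm\beta'$. We claim that for real $u\in e^{\tau\varphi}H^1$,
\begin{equation}\label{mor}
\|e^{-\tau\varphi}u\|_{L^2}\le C\ep^{-1}\|e^{-\tau\varphi}Lu\|_{L^2}.
\end{equation}
We use a multiplier of Rellich type. Related identities for water waves appear in \cite{IPTT}.

Put $v:=e^{-\tau\varphi}u$ and $v_E:=e^{-\tau\varphi}Eu$. Multiply $Lu$ by $e^{-2\tau\varphi}u'/V$ and integrate. Since $2u'Ku=\Im(Eu)^2$,
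\begin{equation}\label{rell}
\int\frac{e^{-2\tau\varphi}}{V}\,u'Lu=\tau\int v^2-\frac\ep2\Im\int\frac{v_E^2}{V}.
\end{equation}

We have $\hat v_E(k)=e(k-i\tau)\hat v(k)$. Split $v_E=v_1+v_2$, where $v_1$ contains the frequencies $k\ge-1$ and $v_2$ contains the rest. The symbol decays exponentially as $k\to+\infty$ and grows linearly as $k\to-\infty$. So $\|v_1\|_{H^1}+\|v_2\|_{H^{-1}}\le C\|v\|_{L^2}$, and
\[
\Big|\int V^{-1}v_1(v_1+2v_2)\Big|\le C\|v\|_{L^2}^2.
\]
Away from $k=0$ the transform of $1/V$ is a function that decays faster than any power, uniformly in $\ep$. In $v_2^2$ the two frequencies have the same sign. Therefore
\[
\Big|\int V^{-1}v_2^2\Big|\le C\iint_{k_1,k_2<-1}\frac{|k_1k_2|\,|\hat v(k_1)\hat v(k_2)|}{(|k_1|+|k_2|)^{6}}\,dk_1dk_2\le C\|v\|_{L^2}^2.
\]
So the last term of \eqref{rell} can be absorbed, and
\[
\|v\|_{L^2}^2\le C\|e^{-\tau\varphi}Lu\|_{L^2}\|e^{-\tau\varphi}u'\|_{L^2}.
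\]
Since $|k\coth k|\ge c\jb{\Re k}$ for $|\Im k|\le1$, the identity $\ep Ku=Vu-Lu$ gives
\[
\ep\|e^{-\tau\varphi}u'\|_{L^2}\le C\big(\|v\|_{L^2}+\|e^{-\tau\varphi}Lu\|_{L^2}\big).
\]
The last two inequalities imply \eqref{mor}.

\subsection{The linear estimate}
The operators $e^{\mp\beta'\varphi}Le^{\pm\beta'\varphi}$, with domain $H^1$, are adjoint to each other in $L^2$. By \eqref{mor} both are bounded below, so both are invertible. Thus for $G\in H^2_{\beta'}$ there is a unique $u\in e^{\beta'\varphi}H^1$ with $Lu=G$. Using $\ep Ku=Vu-G$ three times gives
\[
\|e^{-\beta'\varphi}u\|_{H^3}\le C\ep^{-4}\|G\|_{2,\beta'}.
\]
This solution decays upstream but might grow downstream.

We have $L_+u=G_1:=G+(d_\ep^3-V)u$. Since $\gamma\ge2\beta'$, we get $\|G_1\|_{2,\beta'}\le C\ep^{-4}\|G\|_{2,\beta'}$. Define $A$ by \eqref{select}, noting that $\ell'(k_+)=-\ep(1+o(1))$. Put
\[
G_2:=G_1-L_+\big(\chi\Re(Ae^{ik_+\varphi})\big).
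\]

In the strip $|\Im k|\le\beta'$ we have $|\ell|\ge c$ for $|k|\le c/\ep$. Elsewhere in the strip, $k\coth k$ is exponentially close to $\pm k$. So the only zeros of $\ell$ in the strip are the simple zeros $\pm k_+$, and $|\ell(k)|\ge c\ep^2\jb{\Re k}$ on its boundary.

Since $\hat G_2(\pm k_+)=0$, the quotient $\hat G_2/\ell$ is holomorphic in the strip. By the Paley--Wiener theorem it is the transform of some $\eta$ with $\|\eta\|_{3,\beta'}\le C\ep^{-2}\|G_2\|_{2,\beta'}$. (This step is Lemma 3 of \cite{Beale}.)

The operator $L_+$ is injective on $e^{\beta'\varphi}H^1$, so $u=\chi\Re(Ae^{ik_+\varphi})+\eta$. The function $u$ is unique and determines $A$ and $\eta$. Each step above loses only a fixed power of $\ep$. This proves (i).

\subsection{The mapping and Lipschitz estimates}
Write $[u]:=(X,u,Ku,u')$. Define smooth functions $\mathfrak q$ and $\mathfrak q_+$ by
\[
|g'|^2B(u)=Lu+\mathfrak q(\varphi,[u]),\qquad d_\ep^2B_+(u)=L_+u+\mathfrak q_+([u]).
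\]
They are defined for all real $X$ and small $u,Ku,u'$, and their derivatives are bounded. They have the following properties.
\begin{itemize}
\item $\mathfrak q_+$ does not depend on $X$, and it vanishes to second order at $0$.
\item By \eqref{expand}, $\mathfrak q(\varphi,0)$ and $\nabla\mathfrak q(\varphi,0)$ are $O(\ep^Ne^{-\gamma|\varphi|})$, as are their $\varphi$-derivatives.
\item For $\varphi\ge1$ and $|X|\le\varphi/2$, the difference $\mathfrak q-\mathfrak q_+$ and its derivatives are $O(e^{-\gamma\varphi/2})$.
\end{itemize}
Since $L_+T_A=-\mathfrak q_+([\St_A])$, we have $\Rc=\Rc_1+\Rc_2+\Rc_3$ with
\begin{align*}
\Rc_1&:=\mathfrak q(\varphi,[u])-\chi\mathfrak q_+([u]),\\
\Rc_2&:=\chi\big(\mathfrak q_+([u])-\mathfrak q_+([\St_A])\big),\\
\Rc_3&:=(V-d_\ep^3)\chi T_A-\ep(1-\chi)K(\chi T_A)+\ep\chi K\big((1-\chi)T_A\big).
\end{align*}
Here $u=\chi\St_A+\eta$, and $[\St_A]$ stands for the last three components only.

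Let $(A,\eta)\in\mathcal B$. Lemma \ref{stokes} and the boundedness of $K$ on spaces with one-sided weights show that each of the following is $O(\ep^{-M}\rho)$:
\begin{enumerate}[(a)]
\item the norm of $[u]$ in $e^{2\beta\varphi}H^2(-\infty,1)$;
\item the norm of the last three components of $[u]-[\St_A]$ in $e^{-2\beta\varphi}H^2(0,\infty)$;
\item the norm of $[\St_A]$ in $W^{2,\infty}$;
\item the supremum of $|X|/\jb\varphi$.
\end{enumerate}
Now move $(A,\eta)$ within $\mathcal B$ by an amount $\Theta$ in the norm $\|\cdot\|_\beta$. The functions in (a) and (b) change by $O(\ep^{-M}\Theta)$ in the same norms, with $\beta$ in place of $2\beta$. By \eqref{TA}, the function $[\St_A]$ and its first two derivatives change by $O(\ep^{-M}\Theta\jb\varphi)$, and $X$ changes by $O(\ep^{-M}\Theta\jb\varphi^2)$.

We estimate the three terms using Taylor's theorem and the fact that $H^2$ is an algebra.

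\emph{The term $\Rc_1$.} Its parts of order zero and one in $[u]$ have coefficients $O(\ep^Ne^{-\gamma|\varphi|})$. The rest is quadratic. For $\varphi\le1$ it is controlled by (a). For $\varphi\ge1$ it carries the factor $e^{-\gamma\varphi/2}=e^{-4\beta\varphi}$, which absorbs the weight and all powers of $\jb\varphi$.

\emph{The term $\Rc_2$.} It is the product of $\chi([u]-[\St_A])$ and an average of $\nabla\mathfrak q_+$. By (b) and (c), that average is a multiplier on $H^2(0,\infty)$ of norm $O(\ep^{-M}\rho)$. When $A$ varies, the average changes by a quantity that grows like $\jb\varphi$. The other factor decays at the rate $2\beta$, so the product is still controlled at the rate $\beta$. This is the only place where decay is lost.

\emph{The term $\Rc_3$.} It is linear in $T_A$. Each of its three pieces maps functions that grow like $\jb\varphi$, together with four derivatives, boundedly into $H^2_{2\beta}$. So \eqref{TA} applies.

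Hence each term is $O(\ep^{-M}(\ep^N+\rho^2))$ in $H^2_{2\beta}$ and changes by $O(\ep^{-M}\rho\Theta)$ in $H^2_\beta$. Since $\rho^2=\ep^N$, this proves (ii) and (iii). \qed

\section{The size of the ripple}\label{S7}

In this section $z$ is any steady flow that satisfies \eqref{H}. We put $T:=\ep^{-3/2}$, so that $e^{-cT}$ is negligible compared with every $e^{-C/\ep}$.

\subsection{A differential equation for the surface}
Following Lewy \cite{Lewy}, we read Bernoulli's law as an ordinary differential equation in the mirror image of the fluid. The function $p:=z^{*\prime}$ is holomorphic for $0<\psi<1$. On the surface write $z'=q^{-1}e^{i\theta}$ and put
\[
P:=p/z'=e^{-2i\theta},\qquad Q:=P/p^2=q^2.
\]
Then \eqref{bern} says that $z-z^*=i\ep(1-Q)$. Differentiating gives
\begin{equation}\label{odew}
i\ep Q'=p-\frac1{pQ},\quad\text{or equivalently}\quad i\ep\Big(P'-\frac{2p'}pP\Big)=p^3\Big(1-\frac1P\Big).
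\end{equation}
These equations are exact. The coefficient $p$ depends on the unknown flow, but \eqref{H} controls it well enough.

The function $s:=w+W^*(w)$ is univalent for $0\le\psi\le2$, by reflection in $\psi=1$, and $p=f'(s)s'(w)$. We take
\[
Z:=\int f'(s)^3\,ds,\qquad Z\text{ real for real }s,
\]
as the independent variable and write $x:=\Re Z$. Then $v:=P-1$ satisfies
\begin{equation}\label{ode}
v_Z=-\frac i\ep\frac{nv}{1+v}+\mu(1+v),\qquad n:=s'(w)^2,\quad\mu:=2(\log p)_Z.
\end{equation}
The surface $\psi=0$ becomes a graph $\Gamma$ over the real $Z$-axis, on which $\Im Z=O(\ep)$.

We need a region $\U$, independent of $\ep$, on which $s$ is a holomorphic function of $Z$. For a general bed, $\Re f'^3\ge c$ on a thin strip about $\R$. So we can take $\U=\{|\Im Z|<3H\}$ for some small $H>0$, and we put $\lambda:=1$.

For a step we take $H=\min(1,d^3)$ and $\lambda:=1+|Z-iH|^{-1}$. We use the following lemma, which is proved in Section \ref{S8}.

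\begin{lemma}\label{geom}
For a step, normalize $Z$ so that $\Re Z=0$ at the mirror image $s_B$ of the convex corner. There is $r_0>0$ such that $s(Z)$ is holomorphic on
\[
\U:=\{-r_0<\Im Z<H+r_0\min(1,|x|)\},
\]
where $f'$ is continued across the shallow part of the bed. On $\U$ we have $\Im s\le2-c$. Outside any neighborhood of $iH$, the function $f'$ is bounded above and below and $(\log f')_Z=O(e^{-c|x|})$. As $Z\to iH$ we have $s\to s_B$ and
\begin{equation}\label{corner}
|f'|^2=(1+o(1))\Big(\frac{(\pi+3\alpha)|Z-iH|}{|1-d^{-\pi/\alpha}|}\Big)^{\nu},\qquad2(\log f')_Z=\frac{\nu+o(1)}{Z-iH}.
\end{equation}
\end{lemma}

By Lemma \ref{stokes} and \eqref{H}, the functions $W_A'-\delta$ and $W_A''$ are $O(\ep^{18})$. So in both cases, on the part of $\U$ that lies above $\Gamma$ and has $x\le T+2$,
\begin{equation}\label{coef}
n=1+O(\ep),\qquad|\Im n|\le C\ep\jb x^{-3},\qquad|\mu|\le C\jb x^{-3}\lambda.
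\end{equation}
Near the corner, the factor $s'(w)$ contributes $O(\ep|Z-iH|^{-3\nu/2})$ to $\mu$, and $3\nu/2<1$.

\subsection{Descending paths}
Equation \eqref{ode} is strongly damped in the direction of decreasing $\Im Z$.

\begin{lemma}\label{barrier}
There is $c_1>0$ with the following property. Let $Z(l)$ be a piecewise smooth path, parametrized by arclength, with $\sigma:=-\Im Z'>0$. Suppose that along it $|n-1|\le\frac12$ and that a function $m(l)>0$ satisfies
\[
|\Im n|+m\le c_1\sigma,\qquad\ep|\mu|\le c_1\sigma m,\qquad-\ep m'\le c_1\sigma m.
\]
If a solution of \eqref{ode} has $|v|\le m$ at the initial point, then it continues along the whole path with $|v|\le m$.
\end{lemma}

\begin{proof}
At a point where $|v|=m$,
\[
\frac{d|v|}{dl}\le\frac m\ep\big(-\sigma\Re n+|\Im n|+Cm\big)+2|\mu|\le-\frac{\sigma m}{4\ep}+2|\mu|<m'.\qedhere
\]
\end{proof}

Fix a small $r>0$ and put
\[
\sigma_r(x):=r\jb x^{-3/2},\qquad\m:=\ep\jb x^{-3/2}\lambda.
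\]
All the paths below have $\sigma\ge\sigma_r/2$ and lie in $x\le T+2$. They never move to the left where $x<-T$. For a step they also keep a distance at least $R\ep/2$ from $iH$.

On such paths $m=C_0\m$ satisfies the hypotheses of Lemma \ref{barrier}, if we choose first $C_0$ large, then $R$ large, then $\ep$ small. The first two hypotheses follow from \eqref{coef}. For the third, $\ep\jb x^{-1}\ll\sigma_r$ when $|x|\le T+2$, while further upstream the factor $\jb x^{-3/2}$ does not decrease along the path. Also $\ep|\lambda'|/\lambda\le c_1\sigma/2$ once $R$ is large.

Let $\mathcal C^-$ be such a path running from $x=-\infty$ to $x=T+2$. Solve \eqref{ode} along it with $v=0$ at $x=-j$, and let $j\to\infty$ along a subsequence. Continue the limit down each vertical segment from $\mathcal C^-$ to $\Gamma$. This gives a solution $P^-$ which is holomorphic between $\Gamma$ and $\mathcal C^-$ and satisfies $|P^--1|\le C_0\m$.

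This solution is the physical one. Indeed, on the surface the difference $P^--P$ solves a linear equation with coefficient
\[
\frac{2p'}p-\frac{ip^3}{\ep P^-P}.
\]
The real part of this coefficient is integrable near $\varphi=-\infty$. So the difference can tend to zero there only if it vanishes identically.

\subsection{Reading off the amplitude}
Write $k:=k_A=d_\ep^3/\ep+o(1)$ and $\varpi:=2\pi/k$. Let $w_1=\varphi_1+i\psi_1$ be a point with $\Re Z(w_1)=T$ that lies a fixed distance below $\mathcal C^-$. We claim that
\begin{equation}\label{read}
(1+o(1))\,k|A|=\Big|\frac1\varpi\int_{w_1}^{w_1+\varpi}(P^--1)e^{ikw}\,dw\Big|+O(e^{-cT}).
\end{equation}

On the surface near $\varphi_1$, \eqref{H} and \eqref{SA} give
\[
P-1=-2i\St_A'+O(|A|^2\ep^{-2})+O(e^{-cT}).
\]
So \eqref{read} holds if the integral is taken over $[\varphi_1,\varphi_1+\varpi]$ instead.

By Cauchy's theorem it remains to show that the two vertical sides of the rectangle cancel. By \eqref{H}, $p(w+\varpi)-p(w)=O(e^{-cT})$ on the left side, and $Q(\varphi_1+\varpi)-Q(\varphi_1)=O(e^{-cT})$. Gronwall's inequality for the first equation in \eqref{odew} then gives $Q(w+\varpi)-Q(w)=O(e^{C/\ep-cT})$ on that side. The same bound holds for $P^-=p^2Q$, and \eqref{read} follows.

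\begin{proof}[End of the proof of Theorem \ref{M1}]
Take $\mathcal C^-$ to be the curve $\Im Z=H+\int_x^\infty\sigma_r$, and choose $w_1$ with $\Im Z(w_1)=H/2$. Then $k\psi_1=H/2\ep+O(1)$ and $|P^--1|\le C\ep$. So \eqref{read} gives $a\le Ce^{-H/2\ep}$.
\end{proof}

\subsection{The step}
We now use complex matching, in the spirit of Kruskal \& Segur \cite{KS}. In the variable $t:=(Z-iH)/\ep$, \eqref{corner} and \eqref{coef} show that the coefficients of \eqref{ode} converge locally uniformly to those of
\begin{equation}\label{in}
\Pc_t=-i\Big(1-\frac1\Pc\Big)+\frac\nu t\Pc.
\end{equation}
The next lemma is proved in Section \ref{S8}.

\begin{lemma}\label{inner}
Let $\nu>0$. For large $|t|$, equation \eqref{in} has holomorphic solutions $\Pc^\pm=1+O(1/|t|)$ in the half planes $\pm\Re t\ge0$. Along any ray in its half plane on which $\Im t\to+\infty$, $\Pc^\pm$ is the only solution of the form $1+O(1/|t|)$. There is $\Lambda\neq0$ such that
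\[
\Pc^-(-i\tau)-\Pc^+(-i\tau)=\Lambda\tau^{3\nu}e^{-\tau}\big(1+O(1/\tau)\big)\quad\text{as }\tau\to+\infty.
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{M2}]
\emph{Two solutions.} Let $\mathcal C^-$ consist of four pieces:
\begin{itemize}
\item the curve $\Im Z=H+\int_x^0\sigma_r$ for $x\le-R\ep$;
\item the segment from its end to $i(H-R\ep)$;
\item the vertical segment from there to $i(H-r)$;
\item the curve $\Im Z=H-r-\int_0^x\sigma_r$ for $0\le x\le T+2$, which stays above $\Im Z=H-4r$.
\end{itemize}
Let $\mathcal C^+$ start at $x=T+2$, run to the left along $\Im Z=H+\int_0^x\sigma_r$ as far as $x=R\ep$, and then go straight to $i(H-R\ep)$. Let $P^+$ be the solution that equals $1$ at the start of $\mathcal C^+$, continued along $\mathcal C^+$ and then vertically downward. By Lemma \ref{barrier}, $|P^+-1|\le C_0\m$.

Near the corner our bounds say that $|P^\pm-1|\le C/|t|+C\ep$. By the Arzel\`a--Ascoli theorem and the uniqueness in Lemma \ref{inner}, for each fixed $\tau\ge R$,
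\begin{equation}\label{match}
P^\pm(Z_\tau)\to\Pc^\pm(-i\tau)\quad\text{as }\ep\to0,\qquad Z_\tau:=i(H-\tau\ep).
\end{equation}

\emph{Their difference.} Put $\Delta:=P^--P^+$ and $D^\pm:=P^\pm_Z-\mu P^\pm$. By \eqref{ode} we have $n/P^\pm=n-i\ep D^\pm$ and $|D^\pm|\le C\m/\ep$. Therefore
\begin{equation}\label{diff}
\begin{aligned}
\frac{\Delta_Z}{\Delta}&=\mu-\frac{in}{\ep P^-P^+}=\mu-\frac{in}\ep-D^+-\frac{D^-}{P^+}\\
&=-\frac{in}\ep+3\mu-(P^++P^-)_Z+O(\m^2/\ep).
\end{aligned}
\end{equation}

Choose $w_1$ with $Z(w_1)=T+i(H-5r)$. Integrate \eqref{diff} from $Z_\tau$ along $\mathcal C^-$ to $x=T$, and then down to $Z(w_1)$. The last two terms contribute $O(1/\tau+\ep)$. Also $3\mu=6(\log p)_Z$ and $n\,dZ=p^3dw$.

Let $\Xi:=\Im\int p^3dw$, normalized to vanish on the surface at $\varphi=-\infty$. Let $w_B$ be the point with $s(w_B)=s_B$. At $Z_\tau$ we have $\Xi=\Xi(w_B)-\tau\ep(1+o(1))$, and $|p|$ is given by \eqref{corner}. At $w_1$ we have $p=d+o(1)$. Use \eqref{match} and Lemma \ref{inner}, and let first $\ep\to0$ and then $\tau\to\infty$. The result is
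\begin{equation}\label{D1}
|\Delta(w_1)|=(1+o(1))|\Lambda|d^6\Big(\frac{|1-d^{-\pi/\alpha}|}{(\pi+3\alpha)\ep}\Big)^{3\nu}\exp\frac{\Xi(w_1)-\Xi(w_B)}{\ep}.
\end{equation}

\emph{The exponent.} On the surface, \eqref{bern} gives $\sin\theta=-\ep q^2q'$. Hence
\[
\Xi_\varphi=-q^{-3}\sin3\theta=3\ep\,q'/q+4q^{-3}\sin^3\theta.
\]
Since $|\theta|\le C\ep\jb x^{-3/2}$, we get $\Xi(\varphi_1)=-3\ep\log d+o(\ep)$. By \eqref{H},
\[
\Xi(\varphi_1+i\psi)=\Xi(\varphi_1)+d_\ep^3\psi+o(\ep)\qquad(0\le\psi\le1).
\]
On the flat parts of the reflected bed $p$ is real, so $\Xi$ is constant there. The convex corner is an endpoint of the shallow part. So $\Xi(w_B)=1$ if $d>1$, while $\Xi(w_B)=\Xi(\varphi_1+i)$ if $d<1$. With \eqref{dep}, both cases give
\begin{equation}\label{D2}
\frac{\Xi(w_1)-\Xi(w_B)}\ep=k\psi_1-\frac H\ep+c_d+o(1).
\end{equation}
This equals $-5r/\ep+O(1)$, so $|\Delta(w_1)|\ge ce^{-5r/\ep}$.

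\emph{The solution $P^+$ carries no ripple.} The function $W_A''$ is bounded and holomorphic for $-2<\psi<0$. It has period $\varpi=O(\ep)$ and mean zero. So it is exponentially small at any fixed distance from the edges of that strip.

By \eqref{H} it follows that $|\mu|\le e^{-c_0/\ep}$ where $|x-T|\le2$ and $\Im Z\ge H/2$. The constant $c_0>0$ does not depend on $r$. Lemma \ref{barrier} with constant $m$ now gives $|P^+-1|\le e^{-c_0/2\ep}$ in that region, below $\mathcal C^+$. We take $r<c_0/10$, so that this bound is $o(|\Delta(w_1)|)$.

\emph{Conclusion.} On the segment from $w_1$ to $w_1+\varpi$, \eqref{diff} now gives
\[
P^--1=\Delta(w_1)e^{-ik(w-w_1)}(1+o(1)).
\]
So \eqref{read} becomes $k|A|=(1+o(1))|\Delta(w_1)|e^{-k\psi_1}$. Insert \eqref{D1} and \eqref{D2}, and use $a=(1+o(1))\,\ep d^{-2}k|A|$. This is \eqref{law}.
\end{proof}

\section{Two lemmas from complex analysis}\label{S8}

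\begin{proof}[Proof of Lemma \ref{geom}]
After a translation in $s$, the Schwarz--Christoffel formula reads
\[
f'(s)=\Big(\frac{1+d^{\pi/\alpha}e^{\pi s}}{1+e^{\pi s}}\Big)^{\alpha/\pi}.
\]
The convex corner $s_B$ is the zero of $f'$ on $\Im s=1$. The concave corner $s_A$ is the singularity on that line. A left--right reflection and a scaling exchange $d$ and $1/d$, so we may assume $d>1$ and $H=1$.

On $\Im s=1$ we have $\Im Z=1$ to the left of $s_B$, and $\Im Z=d^3$ to the right of $s_A$. Between the corners, $Z=i+le^{3i\alpha}$ with $l>0$. At $s_A$, either $Z\to\infty$ or $Z$ has a limit with imaginary part $d^3$.

For $x\in\R$, solve $ds/dy=i/f'(s)^3$ starting from the real point where $Z=x$. Along this trajectory $Z=x+iy$. It cannot reach infinity in finite time. So it can leave the strip $0<\Im s<1$ only in one of four ways:
\begin{itemize}
\item through the shallow part of the bed, at $y=1$;
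\item at $s_B$, with $x=0$ and $y=1$;
\item through the deep part of the bed or at $s_A$, at $y=d^3$;
\item through the face of the step.
\end{itemize}
On the face, $\Im(ds/dy)$ has the sign of $\cos3\alpha$. So the last case is impossible for $\pi/6\le\alpha\le\pi/2$. For $\alpha<\pi/6$ it requires $x>0$ and $y=1+x\tan3\alpha$.

The set of $x$ whose trajectory crosses the shallow part is open. So is the set of $x$ whose trajectory is still inside the strip at $y=1$. The first contains all large negative $x$, the second contains all large positive $x$, and together they cover $\R\setminus\{0\}$. Hence they are $(-\infty,0)$ and $(0,\infty)$, and the trajectory with $x=0$ ends at $s_B$.

For $x<0$ we continue the trajectories by reflection in $\Im s=1$. For $x>0$ they continue at least to the height $1+c\min(1,x)$. This defines $s(Z)$ on $\U$. After decreasing $r_0$, the bounds away from $i$ follow from compactness and the behavior of $f'$ at the two ends.

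Near $s_B$ we have
\begin{align*}
|f'|^{\pi/\alpha}&=(1+o(1))\frac{\pi|s-s_B|}{|1-d^{-\pi/\alpha}|},\\
Z-iH&=(1+o(1))\frac{\pi f'^3\,(s-s_B)}{\pi+3\alpha}.
\end{align*}
These formulas hold on the logarithmic cover at $s_B$, for $d<1$ as well. The local inverse that they define agrees with $s(Z)$ on the line $x=0$, and hence on $\U$ near $iH$. Since $3+\pi/\alpha=2/\nu$, they give \eqref{corner}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{inner}]
Write $\Pc=1+v$ and consider
\[
v(t)=\int_\infty^te^{i(t'-t)}\Big(\frac{iv(t')^2}{1+v(t')}+\frac{\nu(1+v(t'))}{t'}\Big)dt',
\]
where the integral is taken along the ray $t'\in t+(\pm1+i)[0,\infty)$. The kernel decays exponentially along the ray. Work on the set of $t$ whose ray avoids a large disc $|t'|\le R_0$. There the right side is a contraction on a ball of holomorphic functions in the norm $\sup|tv(t)|$. This gives $\Pc^\pm$ on a neighborhood of $\{\pm\Re t\ge0,\ |t|\ge2R_0\}$.

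The difference of two solutions of the form $1+O(1/|t|)$ has logarithmic derivative $-i+O(1/|t|)$. Unless it is zero, it grows exponentially along any ray on which $\Im t\to+\infty$. This proves uniqueness. It also shows that $\Pc^-=\Pc^+$ on the positive imaginary axis.

Suppose that $\Pc^-=\Pc^+$ at a point of the negative imaginary axis as well. Then the two solutions form one function, which is single valued and bounded near infinity. So it has a convergent expansion $\sum_{j\ge0}c_j\tau^{-j}$ in $\tau=it$, with $c_0=1$. In this variable \eqref{in} reads $\Pc-1=-\Pc\Pc_\tau+\nu\Pc^2/\tau$. Therefore
\[
c_{j+1}=\sum_{l=0}^j(l+\nu)c_lc_{j-l}.
\]
Every term is positive, so $c_{j+1}\ge(j+\nu)c_j$ and the series diverges. This is a contradiction. (The recurrence is the one in \cite{CVB,TCV}. The link between divergence and a nonzero Stokes constant is classical; see for instance \cite{BGLP}.)

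So $\Pc^--\Pc^+$ does not vanish on the negative imaginary axis. The computation \eqref{diff} applies to it with $\ep=n=1$, $\mu=\nu/t$ and $\m=1/|t|$. It shows that $\tau^{-3\nu}e^\tau(\Pc^--\Pc^+)(-i\tau)$ changes only by a factor $1+O(1/\tau)$ between $\tau$ and any larger value. Hence it has a nonzero limit $\Lambda$, with the stated error.
\end{proof}

\section{Conclusions and questions}\label{S9}

At low speed a steady flow exists over every submerged bed, and its wake is exponentially small. Behind a step, the size of the wake is governed by the convex corner and by the Froude number of the shallow side.

We have proved uniqueness only within the small ball $\mathcal B$. Likewise, Theorem \ref{M2} excludes waveless flows only among those that satisfy \eqref{H}. We do not know whether a slow flow that is uniform upstream can be far from the flow under a rigid lid.

The lower bound is special to beds with one dominant corner. A rectangular block has two convex corners at the same depth, and their ripples should cancel at a sequence of speeds. Drag-free flows of this kind were computed by Forbes \cite{Forbes} for semi-elliptical obstacles. To prove that they exist at low speed, one would have to combine Section \ref{S7} with the symmetry of the bed.

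Finally, our obstacles do not pierce the surface. For a stern with a single corner, Vanden-Broeck \& Tuck \cite{VBT} conjectured that no waveless flow exists, and \cite{TCV} gives a formal argument for this. Lemma \ref{inner} covers the inner problem at such a corner. What is missing is an analogue of \eqref{H} that holds up to the stagnation point on the hull.

\end{document}
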